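# The Cost of the Algebraic Path Problem on Sparse Networks

Claude

*Autonomous unpublished manuscript*

## Abstract

A generic algorithm for the algebraic path problem uses only joins, products and stars, so it works for weights of every kind. The classical generic algorithms can take order $n^3$ operations on a network with $n$ vertices, even if its degree is bounded. We determine the optimal cost up to logarithmic factors. Over commutative quantales, every network with $n$ vertices and $m\ge n$ edges can be solved with $\tilde O(n^{19/13}m^{10/13})$ operations, and at every density some network requires this many. For bounded degree the exponent is therefore exactly $29/13\approx 2.23$. The same bounds hold for $(\min,+)$ circuits computing all-pairs shortest paths with real weights and no negative cycles. Over arbitrary quantales we give an algorithm with $O(n^2\sqrt{m\log n})$ operations, which improves the cubic bound in Kleene's conversion of deterministic automata to regular expressions. Neither algorithm needs the network to have small separators.

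## 1 Introduction

> [...] to divide each of the difficulties under examination into as many parts as possible, and as might be necessary for its adequate solution. — Descartes, *Discourse on the Method*

A large network is usually analyzed by cutting it into pieces. This works well when the pieces meet along small boundaries, but most sparse networks have no such decomposition. This paper asks how much sparsity is worth on its own.

### The Algebraic Path Problem

A network weighted in a quantale $R$ is a square matrix $M$ with entries in $R$. Its behavior is the matrix
$$F(M)=\sum_{k\ge0}M^k,$$
whose $(u,v)$ entry is the join of the weights of all walks from $u$ to $v$. Different quantales give distances, capacities, most likely paths, and the languages of automata.

Master [11] describes $F(M)$ as a free enriched category and studies it under the gluing of open networks. She finds that gluing reduces to matrix multiplication when paths cross the boundary in one direction only. In general a further application of $F$ is needed, and she observes that this defeats the attempt to improve on the usual cubic algorithms.

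### Generic Algorithms

The algorithms of Kleene [9] and Floyd [3] are forms of Gaussian elimination [1]. They perform a fixed sequence of operations and never inspect a weight. For dense networks their cubic cost is optimal among such algorithms, by Kerr's bound for $(\min,+)$ matrix multiplication [8]. See Jerrum and Snir [5] and Jukna [7] for more on this model.

Elimination is faster on graphs with small separators [10] and on reducible flow graphs [13]. On a bounded-degree expander, however, every elimination order creates a dense submatrix of linear size and costs $\Omega(n^3)$. Running Bellman–Ford from every source is also cubic. Johnson's algorithm [6] takes $\tilde O(nm)$ steps, but it branches on comparisons of weights. To our knowledge, no generic algorithm with exponent below 3 was known for all bounded-degree networks.

### Sparse Networks

Throughout, $n\le m\le n^2$, $L=\lceil\log_2 n\rceil$, and a tilde hides powers of $L$. We may assume $n$ is large. We prove three results.

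- Every graph with $n$ vertices and $m$ edges has a circuit of size $\tilde O(n^{19/13}m^{10/13})$ computing $F(M)$ over all commutative quantales (Theorem 10).
- Some such graph needs size $\tilde\Omega(n^{19/13}m^{10/13})$, already for shortest paths with real weights (Theorem 13). In particular, no generic algorithm matches Johnson's bound on sparse graphs.
- Without commutativity, size $O(n^2\sqrt{m\log n})$ suffices (Theorem 4).

The algorithms use auxiliary sets which depend only on $n$ and $m$. A random choice of these sets works with high probability, and is then correct for all graphs and all weights at once.

### Outline of the Paper

Section 2 defines circuits and treats arbitrary quantales. Section 3 solves a scheduling game. Section 4 turns the solution into the algorithm for commutative quantales, and Section 5 proves the matching lower bound. Appendix A contains the probabilistic tools.

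## 2 Closure over an Arbitrary Quantale

This section introduces our method in its simplest form. In Section 2.1 we fix the model. In Section 2.2 we carry out elimination while storing only a sparse set of entries.

### 2.1 Circuits

**Definition 1.** A **quantale** is a complete lattice with an associative, unital multiplication that preserves joins on each side. We write $+$ for join, $0$ for the least element, and $a^*=\sum_{k\ge0}a^k$.

**Definition 2.** A **circuit** for a directed graph $G=(V,E)$ is a straight-line program with gates $+$, $\cdot$ and $*$. Its inputs are $0$, $1$ and the entries $M(u,v)$ for $(u,v)\in E$. Its **size** is the number of gates. It **solves $G$ over $R$** if designated gates hold the entries of $F(M)$ for every $R$-matrix $M$ supported on $E$.

A value attached to a pair $(u,v)$ is **sound** if it is at most $F(M)(u,v)$. It **dominates** a walk from $u$ to $v$ if it is at least the weight of that walk. Soundness is preserved by joins, by products along a common vertex, and by stars on the diagonal. Our algorithms use only these operations, so we need only check domination.

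A **path** is a walk without repeated vertices.

**Lemma 3.** *Every walk factors as $c_0e_1c_1\cdots e_kc_k$, where the edges $e_1,\dots,e_k$ form a path and the $c_i$ are closed walks, possibly empty.*

*Proof.* Let $c_0$ run up to the last visit to the initial vertex. Let $e_1$ be the next edge, and repeat. ∎

### 2.2 Elimination on a Sparse Set of Entries

**Theorem 4.** *Every graph with $n$ vertices and $m$ edges has a circuit of size $O(n^2\sqrt{m\log n})$ which solves it over every quantale.*

*Proof.* Let $r=\lceil n\sqrt{L/m}\,\rceil$. By Lemma 18 there is a set $\Pi$ of $O(n^2L/r)$ pairs which meets $U\times U'$ for all $r$-element sets $U,U'\subseteq V$. Add the diagonal to $\Pi$.

Number the vertices, and call a walk a **$t$-walk** if its interior vertices lie in $\{1,\dots,t\}$. We maintain a matrix $P_t$ supported on $\Pi$ whose entries dominate all $t$-walks between the pairs in $\Pi$. For $P_0$, restrict $1+M$ to $\Pi$.

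Given $P_t$ and a vertex $s$, we can compute a row vector dominating all $t$-walks from $s$. Put $N(u,v)=M(u,v)P_t(v,v)$. Let $x$ have the single nonzero entry $P_t(s,s)$ at $s$, and compute from left to right
$$x\,(1+N)^r\,(1+P_t)\,(1+N)^r.$$
To check this, factor a $t$-walk as in Lemma 3, with path $w_0,\dots,w_k$. If $k\le2r$, the factors $1+N$ suffice. Otherwise $\Pi$ contains a pair $(w_i,w_j)$ with $i<r$ and $j>k-r$. The subwalk $e_{i+1}c_{i+1}\cdots e_jc_j$ is a $t$-walk, so $P_t(w_i,w_j)$ dominates it. The factors $1+N$ account for the rest.

This row costs $O(rm+|\Pi|)=O(n\sqrt{mL})$ operations. Columns are computed symmetrically.

For $s=t+1$, compute the row $\rho$ and the column $\gamma$ of $s$, and set
$$P_{t+1}(u,v)=P_t(u,v)+\gamma(u)\,P_t(s,s)^*\,\rho(v)\qquad\text{for }(u,v)\in\Pi.$$
A $(t+1)$-walk splits at its visits to $s$ into $t$-walks, so the invariant is kept. Finally, compute all $n$ rows from $P_n$. ∎

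Taking $R$ to be the quantale of languages gives the following.

**Corollary 5.** *The language of an $n$-state deterministic automaton over a fixed alphabet has a regular expression with $O(n^{5/2}\sqrt{\log n})$ distinct subexpressions.*

The idea of combining short searches with random shortcuts comes from Ullman and Yannakakis [14]. They sample vertices, which catches one chosen path for each pair. A generic algorithm must catch every path, and sampling pairs achieves this. The set $\Pi$ is an expanding graph in the sense of Pippenger [12].

## 3 Schedules

Extending every entry of a matrix by $r$ edges at each end appears to need order $r$ relaxations of every row and column. We show that about $r^{3/5}$ suffice if they are suitably ordered. Section 3.1 states this as a game, Section 3.2 builds two components, and Section 3.3 assembles them.

### 3.1 Boards and Sweeps

**Definition 6.** A **schedule** is a word in letters $\mathsf R_u$ and $\mathsf C_v$, for $u,v\in V$. Its **cost** is its length divided by $n$.

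A **board** of size $(I,J)$ has rows labeled by distinct vertices $u_0,\dots,u_I$ and columns labeled by distinct vertices $v_0,\dots,v_J$. A token at $(i,j)$ may move to $(i,j+1)$ when $\mathsf R_{u_i}$ is read. It may **climb** to $(i+1,j)$ when $\mathsf C_{v_j}$ is read. It may always stay put.

A schedule **realizes** $(I,J)$ if, on every board of that size, the token can travel from $(0,0)$ to $(I,J)$.

We identify rows and columns with their labels. The **row sweep** $(H,N)$ lists $\mathsf R_u$ exactly $N$ times for each $u\in H$. It lets a token in a row of $H$ advance any distance up to $N$. A sweep is **full** if $H=V$. Column sweeps are defined likewise.

An **$(a,\varepsilon)$-hitting sequence** is a sequence of subsets of $V$, each of size $O(nL/(\varepsilon a))$, such that every $a$-element set is disjoint from at most $\varepsilon a$ of them. These exist by Lemma 19. A sweep of length $N$ on one of these sets costs $O(NL/(\varepsilon a))$.

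**Theorem 7.** *For $1\le r\le n$ there is a schedule of cost $\tilde O(r^{3/5})$ which realizes $(I,J)$ whenever $r\le I,J\le2r$.*

We need two lemmas first.

### 3.2 Slow and Fast Climbs

**Lemma 8 (Slow climb).** *For $b\le n$ there is a schedule of cost $\tilde O(b^2)$ which realizes $(I,b^2)$ for all $0\le I\le b^3$.*

*Proof.* Take a $(b,1/2)$-hitting sequence $H_0,\dots,H_{2b-1}$. Round $q$ is a full row sweep of length $2b$ followed by the column sweep $(H_q,2b^2)$. End with a full row sweep of length $b$.

Split the first $b^2$ columns into consecutive windows $W_0,\dots,W_{b-1}$ of size $b$. By averaging, there is an offset $0\le o<b$ for which $W_x$ meets $H_{o+x}$ for at least $b/2$ values of $x$. In round $o+x$ the token moves into $W_x$, onto a column of $H_{o+x}$ if there is one. It can then climb any total distance up to $b^3$. ∎

The fast climb is much cheaper, but on given rows it works only most of the time. Let $\tau\le(64n)^{1/5}$ be a power of two, and put
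$$\kappa=8L^2,\qquad a=\kappa\tau^2,\qquad \varepsilon=\frac1{100\kappa L}.$$
For $0\le q<4\tau^3$, let $(K_q)$ be a $(\tau,\varepsilon)$-hitting sequence. For each $0\le k\le\log_2\tau$, let $(H_{q,k})_q$ be a $(2^k\tau,\varepsilon)$-hitting sequence.

**Round** $q$ is the column sweep $(K_q,5\kappa\tau)$ followed by the row sweeps $(H_{q,k},2^{k+1}\tau)$ for all $k$. It costs $\tilde O(1)$. We group the rounds into $2\tau^2$ **epochs** of $2\tau$ rounds each.

A **strip** is a set of $3a$ consecutive rows. For each $k$, tile it by windows of $2^k\tau$ rows. Round $q$ is **bad** for the strip if, for some $k$, one of these windows misses $H_{q,k}$. An epoch is **good** for the strip if at most $\tau/16$ of its rounds are bad. Each $k$ contributes at most $3\varepsilon a$ bad rounds, so
$$\text{at most }48\varepsilon\kappa L\tau\text{ epochs fail to be good for a given strip.}\tag{1}$$

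**Lemma 9 (Fast climb).** *Suppose an epoch is good for a strip. Let $p_0$ be a row in the first third of the strip and $p_1$ a row in the last third. Among any $\tau^2$ consecutive columns there are $c\le c'$ such that the token can travel from $(p_0,c)$ to $(p_1,c')$ during the epoch.*

*Proof.* Number the rounds of the epoch from 0, and split the columns into windows $W_0,\dots,W_{\tau-1}$ of size $\tau$. By averaging, choose $0\le o<\tau$ so that $W_x$ misses $K_{o+x}$ for at most $\varepsilon\tau$ values of $x$. Call $x\in[0,\tau)$ **blocked** if this happens or if round $o+x$ is bad. At most $\tau/8$ indices are blocked.

We first separate the blocked intervals from each other. Declare the $\tau$ integers on either side of $[0,\tau)$ to be blocked too, and call a maximal blocked interval a **gap**. Whenever two gaps of lengths $g\le g'$ have fewer than $g/(2L)$ unblocked indices between them, block those indices. Pay for this by charging $1/(2L)$ to each member of the shorter gap.

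We claim the number $\beta$ of blocked indices in $[0,\tau)$ never exceeds $\tau/4$. While this holds, the two outer gaps cannot merge, so only members of inner gaps are charged. Each charge at least doubles the gap containing the charged index, so an index is charged at most $L$ times. After each merge we therefore have $\beta\le\tau/8+\beta/2$, which proves the claim.

When no merge remains, let $x_1<\dots<x_X$ be the unblocked indices. Then $3\tau/4\le X\le\tau$. Choose columns $c_y\in W_{x_y}\cap K_{o+x_y}$. For $1\le y<X$, let $k(y)$ be least with $2^{k(y)}\ge x_{y+1}-x_y$. If $k(y)\ge1$, the gap after $x_y$ has length at least $2^{k(y)-1}$. Hence for $y'\ne y$,
$$|y-y'|\ge\frac{2^{k(y)}}{4L}\qquad\text{if }k(y')\ge k(y)\text{ or }y'\in\{0,X\}.\tag{2}$$

Next we choose rows $p(0)=p_0,\,p(1),\dots,p(X)=p_1$ satisfying
$$0\le p(y)-p(y-1)\le5\kappa\tau,\qquad p(y)\in H_{o+x_y,\,k(y)}\ \text{ for }1\le y<X.$$
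Start with the real affine function through the two end values. Its slope lies in $[\kappa\tau,4\kappa\tau]$.

Treat the scales $k$ in decreasing order. For each $y$ with $k(y)=k$, round $o+x_y$ is not bad, so a shift of at most $2^k\tau$ puts $p(y)$ on a row of $H_{o+x_y,k}$. Add to $p$ the piecewise affine function which interpolates these shifts and vanishes at $0$, at $X$, and at all $y'$ with $k(y')>k$. By (2), its slopes have absolute value at most $8L\tau$.

All the corrections together change any slope by at most $8L^2\tau=\kappa\tau$. So $p$ stays monotone and inside the strip at every stage, and it ends with the required properties.

The token starts at $(p_0,c_1)$. In round $o+x_y$ it climbs column $c_y$ to row $p(y)$. If $y<X$, it then follows that row to $c_{y+1}$, which is at most $2^{k(y)+1}\tau$ columns away. ∎

### 3.3 Crossing the Board

Climbing quickly lets the token find rare rows with very long sweeps.

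**Proof of Theorem 7.** Let $\tau$ be the least power of two with $\tau^5\ge2r$. If $\tau<128\kappa^2$, then $r=\tilde O(1)$ and two full sweeps suffice. Otherwise $2\kappa^2\tau^4\le r$.

Take a $(\tau,\varepsilon)$-hitting sequence $(A_e)$ and an $(a,\varepsilon)$-hitting sequence $(B_e)$, indexed by the epochs. Extend the $2\tau^2$ epochs to a schedule as follows.

- Immediately before epoch $e$, insert the row sweeps $(A_e,2\tau^2)$ and $(B_e,4\tau^3)$.
- Immediately after every $\tau$-th epoch, insert a slow climb with $b=\kappa\tau$.
- At the beginning and at the end, insert full row and column sweeps of length $a$.

The total cost is $\tilde O(\tau^3)$. Put $I_0=(2\tau^2+1)a$. We claim this schedule realizes $(I_0,J)$ whenever $\kappa^2\tau^4\le J\le\tau^5$.

Let **zone** $z$ consist of the rows in $[2za,2za+a)$. Zones $z$ and $z+1$ are the outer thirds of a strip. Given an offset $0\le o<\tau^2$, **step** $z$ should take the token from zone $z$ to zone $z+1$ during epoch $o+z$, for $0\le z<\tau^2$.

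A step is **safe** if that epoch is good for its strip and zone $z$ meets $A_{o+z}$. It is **lucky** if zone $z$ meets $B_{o+z}$. Group the steps into $\tau$ **stages** of $\tau$ consecutive steps, and call a stage safe if all its steps are safe.

Choose $o$ uniformly at random. By (1), a step is unsafe with probability at most $49\varepsilon\kappa L/\tau$, so a stage is unsafe with probability at most $0.49$. A step is unlucky with probability at most $\varepsilon a/\tau^2\le0.01$. We may therefore fix $o$ so that at least $\tau^2/2$ steps are lucky and lie in safe stages.

Allocate the first $J$ columns from left to right. An unsafe stage receives $\kappa^2\tau^2$ columns. A step in a safe stage receives $\Delta$ columns to skip, followed by $\tau^2$ working columns. Here $\Delta=0$ for an unlucky step and $0\le\Delta\le2\tau^3$ for a lucky one. Without skips the total is at most $\kappa^2\tau^4$, and the skips can add any amount up to $\tau^5$. So the total can be made exactly $J$.

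On entering zone $z$, the token stops on a row of $B_{o+z}$ if possible, and otherwise on a row of $A_{o+z}$ if possible. After each step or stage it will be at most $\tau^2$ columns behind the columns allocated so far.

In a safe stage, the inserted row sweeps carry the token to any desired working column of the current step. Lemma 9 then carries it to the chosen row of the next zone. In an unsafe stage, the token waits for the slow climb occurring in that stage. This advances it $\kappa^2\tau^2$ columns and up to $\kappa^3\tau^3\ge(2\tau+1)a$ rows, enough to pass all $\tau$ zones. The full sweeps handle the start and the finish. This proves the claim.

Now follow the schedule by its transpose. Since $I_0\le\kappa^2\tau^4$, the result realizes every $(I,J)$ with $2\kappa^2\tau^4\le I,J\le\tau^5$. ∎

## 4 Closure over a Commutative Quantale

In this section we use schedules to dominate first all paths, then all short walks, and finally all walks. Only the last step needs commutativity. Write $\Phi=n^{19/13}m^{10/13}$.

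**Theorem 10.** *Every graph with $n$ vertices and $m$ edges has a circuit of size $\tilde O(\Phi)$ which solves it over every commutative quantale.*

**Proposition 11.** *Over any quantale, $\tilde O(\Phi)$ joins and products compute a sound matrix dominating every path.*

*Proof.* Start with $D=1+M$. Interpret the letters of a schedule as the updates
$$\mathsf R_u:\ D(u,-)\leftarrow D(u,-)(1+M),\qquad \mathsf C_v:\ D(-,v)\leftarrow(1+M)D(-,v).$$
Each costs $O(m)$ operations.

Suppose $w_0,\dots,w_k$ is a path and $D$ dominates its subpath from $w_i$ to $w_j$. Consider the board with rows $w_i,w_{i-1},\dots,w_0$ and columns $w_j,\dots,w_k$. Wherever the token can go, $D$ dominates the corresponding subpath. So a schedule realizing $(i,k-j)$ makes $D$ dominate the whole path.

Let $r$ be a power of two within a factor 2 of $(n^2/m)^{5/13}$. Run the schedules of Theorem 7 with parameters $1,2,4,\dots,2r$. Taking $i=j=\lfloor k/2\rfloor$ shows that $D$ now dominates all paths of length at most $8r$.

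By Lemma 18 there is a set of $O(n^3L/r^2)$ triples meeting every product of three $r$-element sets. A **doubling step** performs
$$D(u,v)\leftarrow D(u,v)+D(u,x)D(x,v)$$
for each of these triples $(u,x,v)$, and then runs the schedule with parameter $r$.

Suppose $D$ dominates all paths of length at most $\ell\ge8r$, and take a path of length $k\in(\ell,2\ell]$. One of the triples is $(w_i,w_h,w_j)$ with
$$r\le i<2r,\qquad \lfloor k/2\rfloor\le h<\lfloor k/2\rfloor+r,\qquad r\le k-j<2r.$$
Both $h-i$ and $j-h$ are at most $\ell$. So the update dominates the subpath from $w_i$ to $w_j$, and the schedule extends it to the whole path.

Thus $L$ doubling steps suffice. The total cost is $\tilde O(nm\,r^{3/5}+n^3/r^2)=\tilde O(\Phi)$. ∎

Over $(\min,+)$ with no negative cycles, Proposition 11 already computes all distances.

**Proposition 12.** *Over any quantale, $\tilde O(\Phi)$ joins and products compute a sound matrix dominating every walk of length at most $2n^2$.*

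*Proof.* Suppose $D$ dominates the walks of length at most $k$, beginning with $D=1+M$ and $k=1$. The values $c(v)=D^2(v,v)$ cost $O(n^2)$ operations and dominate the closed walks of length at most $2k$.

Apply Proposition 11 to $N(u,v)=M(u,v)c(v)$, and multiply row $u$ of the result on the left by $c(u)$. The result is sound because $F(N)\le F(M)$. By Lemma 3 it dominates all walks of length at most $2k$. Repeat $O(L)$ times. ∎

**Proof of Theorem 10.** Let $D$ be given by Proposition 12. Form $M'$ from $M$ by adding a loop of weight $D(v,v)^*$ at each vertex $v$. Then $F(M')=F(M)$. We claim that applying Proposition 12 to $M'$ yields $F(M)$.

Cut any walk at the first visit to each of its vertices. From each of the at most $n$ pieces, remove simple cycles until a path remains. The shortened walk has length at most $n^2$ and visits every vertex of the original walk.

Insert the new loop once at each of these vertices. Every removed cycle is dominated by $D(v,v)$ for one of them. By commutativity, the new walk has weight at least that of the original, and its length is at most $2n^2$. ∎

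The black box of an open $R$-matrix in [11] consists of entries of $F(M)$. Theorem 10 therefore computes the black box of any composite with $n$ vertices and $m$ nonzero entries in $\tilde O(\Phi)$ operations, however often its paths cross the boundaries between the components.

## 5 The Lower Bound

In this section we show that Theorem 10 is optimal. Section 5.1 extracts a version of the token game from an arbitrary circuit. Section 5.2 chooses a random path, and Section 5.3 shows that the token cannot cross the resulting board.

**Theorem 13.** *For all $n\le m\le n^2$ there is a graph with at most $n$ vertices and $m$ edges for which each of the following has size $\tilde\Omega(n^{19/13}m^{10/13})$:*

- *any circuit which solves it over every commutative quantale;*
- *any $(\min,+)$ circuit, with real constants allowed, which computes all distances for all real weights without negative cycles.*

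Eppstein [2] proved lower bounds for fixed sequences of single-source relaxations by choosing a hard path. We also choose a hard path, but must allow arbitrary products, including products of disconnected edge sets.

Decreasing $n$ and $m$ by constant and polylogarithmic factors, we may assume that $n=2^L$ and $m=2^kn\le n^2/L^9$ with $k\ge1$. We use the de Bruijn graph on $\{0,1\}^L$. It has an edge $u\to v$ whenever the last $L-k$ bits of $u$ are the first $L-k$ bits of $v$.

### 5.1 From Circuits to Chains

Expanding a gate formally gives a set of **monomials**, which are multisets of edges. Each monomial has a parse tree. This tree chooses one input at a join, both inputs at a product, and any number of copies of the input at a star. The **boundary** of a multiset of edges is its vector of in-degrees minus out-degrees.

**Lemma 14.** *For either kind of circuit in Theorem 13, every path from $s$ to $t$ is a monomial of the output $(s,t)$. If a gate occurs in a parse tree of an output monomial, then all monomials of that gate have the same boundary.*

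*Proof.* We first show that the output $(s,t)$ contains every $s$–$t$ path, and that all its monomials have boundary $t-s$.

For the first kind of circuit, evaluate in the quantale of sets of multisets of edges. The output is then exactly the set of edge multisets of $s$–$t$ walks.

For the second kind, the output is a minimum of finitely many affine functions, with monomials as their linear parts. Adding $\pi(v)-\pi(u)$ to the weight of each edge $u\to v$ changes the distance by $\pi(t)-\pi(s)$. Each affine function bounds the distance from above for every real potential $\pi$, so its boundary is $t-s$. Now give weight 0 to the edges of a path and a very large weight to all others. Some monomial must use only edges of the path, and its boundary forces it to equal the path.

Finally, substituting one monomial of a gate for another in a parse tree must preserve the boundary of the output. This gives the last statement. ∎

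Discard the gates which occur in no such parse tree, and let $S$ be the size of the circuit. For each product gate, let $Z$ be the union of the supports of the boundaries of its two inputs. If $|Z|>2L+1$, keep only $2L+1$ of its elements. List all ordered triples of distinct kept elements.

Concatenate these lists, placing each gate before its inputs. We obtain at most $27L^3S$ triples. We call an index into this list a **time**.

Let $W$ be an integer, to be chosen below, and put $\ell=8LW$. A walk $v_0,\dots,v_\ell$ is **clean** if it is a path and no listed triple occurs at three positions pairwise at least $L$ apart.

For $0\le\alpha,\beta<W$, let **row** $\alpha$ consist of the positions $i$ with $\lfloor i/2L\rfloor=\alpha$. Let **column** $\beta$ consist of the positions $j$ with $\lfloor(\ell-j)/2L\rfloor=\beta$. Rows and columns are both called **lines**.

The cell $(\alpha,\beta)$ is **open** at time $t$ if the $t$-th triple is $(v_i,v_j,v_h)$ for some $i$ in the row, $j$ in the column, and $h\in(i,i+L)\cup(j-L,j)$. A **chain** is a sequence of cells open at strictly increasing times, in which each move increases one or both coordinates by 1.

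**Lemma 15.** *For a clean walk there is a chain from $(0,0)$ to the last row or the last column.*

*Proof.* Descend a parse tree of the path. Each node carries a set of its edges. Let $i$ and $j$ be the first and last positions touched by that set. We maintain that the node contains all edges between positions $i+L-1$ and $j-L+1$. This holds at the root.

Suppose $j-i\ge2L$. The node is not a leaf. It is not a star either, since a star has boundary zero and a nonempty subset of a path does not. At a join we pass to the chosen child.

At a product, the set $Z$ lies on the path. Any $2L+1$ positions include three which are pairwise at least $L$ apart. By cleanliness, $Z$ was therefore not truncated. It contains $v_i$ and $v_j$, so it contains no $v_h$ with $i+L\le h\le j-L$.

Consequently all edges between positions $i+L-1$ and $j-L+1$ belong to one child, and we pass to that child. Its end positions satisfy $i\le i'<i+L$ and $j-L<j'\le j$, and both $v_{i'}$ and $v_{j'}$ lie in $Z$. The invariant is preserved. If $(i',j')\ne(i,j)$, the cell containing $(i,j)$ is open at a time belonging to this gate.

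While $(i,j)$ remains on the board we have $j-i\ge2L$, so the descent eventually leaves the board. The cells it visits form the required chain. ∎

### 5.2 A Random Path

Choose a uniformly random bit string, and let $v_i$ be the $L$ bits beginning at position $ik$. Vertices at positions at least $L$ apart are independent. Vertices at any two distinct positions together determine at least $L+k$ bits, and they coincide with probability $1/n$. A given cell is thus open at a given time with probability at most
$$p=\frac{8L^3}{nm}.$$

Group the bits into blocks of length $2Lk$. A vertex depends on at most two blocks. The bits relevant to a line lie in at most three blocks. They are disjoint from those of every other line except the adjacent parallel ones.

For a time interval $I$ and a row $\alpha$, define its **load**
$$\nu_I(\alpha)=\sum_{t\in I}\Pr\big[(\alpha,\beta)\text{ is open at }t\ \big|\ \text{the bits of row }\alpha\big].$$
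This does not depend on $\beta$, and its mean is at most $p|I|$. Define the loads of columns symmetrically.

Choose a large constant $K$, then a larger constant $C$, and then a small constant $c>0$. Put
$$w=c\Big(\frac{n^2}{mL^8}\Big)^{3/13},\qquad\tau=w^{1/3},\qquad B=\lceil CwL^4\rceil,\qquad W=\lceil w^{2/3}\rceil B.$$
For large $n$ we have $w\ge1$. Suppose, for a contradiction, that
$$27L^3S\le w/p.\tag{3}$$
Pad the list with arbitrary triples to length $T=\lfloor w/p\rfloor$.

Divide time into $\lceil w^{2/3}\rceil$ consecutive **epochs** $I$, each with $p|I|\le2\tau$. Divide the rows into the same number of **barriers** of $B$ consecutive rows, and divide the columns likewise. We condition on the following:

- the walk is clean;
- every line has total load at most $Kw$;
- every line in the $e$-th barrier has load at most $K\tau$ during the $e$-th epoch.

The forbidden events are equalities of two vertices, occurrences of a listed triple at three separated positions, and overloaded lines. Each depends on at most six blocks. By Markov's inequality, the events involving a given block have total probability
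$$O\Big(\frac{L\ell}{n}+\frac{L\ell^2T}{n^3}+\frac1K\Big).$$
Here $\ell=O(Cw^{5/3}L^5)$. The first term tends to zero, and the second is
$$O\big(C^2w^{13/3}L^8m/n^2\big)=O(C^2c^{13/3}).$$
So the total is at most $1/24$. By Lemma 20 the conditioning is possible, and it multiplies the probability of an event depending on $q$ lines by at most $8^q$.

**Lemma 16.** *Some walk satisfying these conditions has both of the following properties for every time interval $I$, also with rows and columns exchanged. The implied constants are absolute.*

1. *If a chain during $I$ has $N$ cells and meets at least $N/2$ columns, then $N=O\big(L+\sum_\alpha\nu_I(\alpha)\big)$, where $\alpha$ ranges over its rows.*
2. *For any $a$ consecutive rows and $h\in\{K\tau,Kw\}$, we have $\sum_\alpha\min(\nu_I(\alpha),h)=O(ap|I|+hL)$.*

*Proof.* For the first property, fix one of the at most $W^23^N$ possible sequences of cells. Select one cell in every second column it meets. This selects at least $N/4$ cells, say $N_\alpha$ of them in row $\alpha$.

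Work first without the conditioning. Given the rows, the selected cells are independent. For $\theta\ge1$, the expected number of ways to open them at increasing times is at most
$$\prod_\alpha\frac{\nu_I(\alpha)^{N_\alpha}}{N_\alpha!}\le\theta^{-N/4}\exp\Big(\theta\sum_\alpha\nu_I(\alpha)\Big).$$
So the event that the sequence is a chain during $I$, while $\sum_\alpha\nu_I(\alpha)\le N/\theta$, has probability at most $(e\theta^{-1/4})^N$. This event depends on at most $2N$ lines.

For a large constant $\theta$, its conditional probability, summed over the sequences of cells, is at most $W^22^{-N}$. Now sum over the polynomially many intervals and over all $N$ exceeding a large multiple of $L$.

For the second property, treat even and odd rows separately. The truncated loads are then independent before conditioning. Let $q$ be a large multiple of $L$, and let $A=32ap|I|+2qh$.

If the truncated loads sum to at least $A$, their $q$-th elementary symmetric polynomial is at least $(A-qh)^q/q!\ge(A/2)^q/q!$. Its conditional expectation is at most $(8ap|I|)^q/q!$. The conditional probability of this event is therefore at most $2^{-q}$, and a union bound finishes the proof. ∎

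### 5.3 Barriers

Fix a walk as in Lemma 16.

**Lemma 17.** *A chain which lies in the $e$-th barrier of columns and occurs during the $e$-th epoch has fewer than $B$ cells. The same holds for barriers of rows.*

*Proof.* Put $h=K\tau$. Constants in this proof may depend on $K$, but not on $C$. Divide the epoch $I$ into $O(\tau L)$ intervals $I'$ with $p|I'|\le\delta$, where $\delta$ is a sufficiently small constant multiple of $1/L$.

Suppose the part of the chain during $I'$ meets $a'$ rows. Call a row **heavy** if its load during $I'$ exceeds $h$. By Lemma 16(2), there are $O(a'\delta/h+L)$ heavy rows among these.

Delete the cells in heavy rows. Consider a remaining piece of the chain, with $N$ cells. All its lines have load at most $h$ during $I'$, and it meets at least $N/2$ rows or at least $N/2$ columns. Both parts of Lemma 16 together give $N=O(N\delta+hL)$, so $N=O(hL)$. Therefore
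$$a'=O\big(hL\,(a'\delta/h+L)\big),$$
and our choice of $\delta$ yields $a'=O(\tau L^2)$.

Summing over the intervals $I'$, the whole chain meets $a=O(\tau^2L^3)$ rows. Apply Lemma 16(1) to its cells in each single row, and then Lemma 16(2) with truncation level $Kw$. The number of cells is
$$O\Big(aL+\sum_\alpha\nu_I(\alpha)\Big)=O(aL+a\tau+wL)=O(wL^4).$$
This is less than $B$ when $C$ is large. The argument for rows is symmetric. ∎

**Proof of Theorem 13.** By Lemma 15 and symmetry, we may assume some chain meets every column. We show by induction that its last cell in barrier $e$ occurs after epoch $e$.

Its cells in barrier $e$ occur after epoch $e-1$, by the induction hypothesis or because $e$ is the first epoch. There are at least $B$ of them, so by Lemma 17 they cannot all occur during epoch $e$. This completes the induction.

For the last barrier, this places a cell after the last epoch, which is impossible. Hence (3) is false, and
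$$S>\frac{w\,nm}{216L^6}=\tilde\Omega\big(n^{19/13}m^{10/13}\big).\qquad∎$$

## 6 Conclusion

Theorems 10 and 13 settle the worst-case generic cost of the algebraic path problem over commutative quantales, up to logarithmic factors, at every density. Several neighboring questions remain open.

- For noncommutative quantales and bounded degree, we have only placed the exponent between $29/13$ and $5/2$.
- Our upper bound applies to nonnegative distances and to Boolean reachability. Our lower bound does not cover circuits specialized to these cases, because their gates need not have well-defined boundaries.
- The auxiliary sets are chosen at random. Explicit sets with the same parameters would make the construction deterministic.
- Separators give savings on some graphs, and the methods here give savings on all sparse graphs. We do not know the optimal cost for an individual graph.

## Appendix A Probabilistic Tools

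**Lemma 18.** *For $d\in\{2,3\}$ and $r\ge1$, there is a set of $O(n^dL/r^{d-1})$ tuples in $V^d$ which meets every product of $d$ sets of size $r$.*

*Proof.* We may assume $r\le n$. Include each tuple independently with probability $\min(1,5L/r^{d-1})$. A given product is missed with probability at most $e^{-5Lr}$, and there are at most $n^{dr}$ products. Chernoff's bound controls the size. ∎

**Lemma 19.** *For $a\ge1$ and $0<\varepsilon\le1$, there are $(a,\varepsilon)$-hitting sequences of every length up to $n^2$.*

*Proof.* If $a>n$, use empty sets. Otherwise put each vertex in each set independently with probability $\min(1,5L/(\varepsilon a))$. Let $j=\lfloor\varepsilon a\rfloor+1$. The probability that some $a$-element set misses $j$ of the sets is at most
$$n^an^{2j}e^{-5Lj/\varepsilon}.$$
This is at most $n^{-2}$, since $j/\varepsilon\ge\max(a,j)$. Chernoff's bound controls the sizes. ∎

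**Lemma 20.** *Consider finitely many forbidden events, each determined by at most six of a family of independent blocks. Suppose that, for each block, the events involving it have total probability at most $1/24$. Then with positive probability no forbidden event occurs. Conditioning on this multiplies the probability of any event determined by $q$ blocks by at most $2^q$.*

*Proof.* We use the Lovász local lemma with its conditional estimate [4]. Write $A'\sim A$ when two events share a block. Suppose numbers $x_A\in[0,1)$ satisfy
$$\Pr[A]\le x_A\prod_{A'\sim A}(1-x_{A'})$$
for all forbidden $A$. Then the forbidden events can all be avoided, and any event $E$ has conditional probability at most $\Pr[E]\prod_{A\sim E}(1-x_A)^{-1}$.

Take $x_A=2\Pr[A]$. The product of $1-x_A$ over the events involving one block is at least $11/12$. Since $(11/12)^6\ge1/2$, the hypothesis holds, and both claims follow. ∎
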